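\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rt}{\mathrm{root}}

\begin{document}
\begin{frontmatter}
\title{Hereditary Product Structure and Near-Linear Induced-Universal Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use hereditary product structure, in the form of the $\ca H$-clique-width of Hlin\v{e}n\'y and Jedelsk\'y, to construct small induced-universal graphs.
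If $\ca H$ has polynomial growth (for instance, if it consists of paths), then all $n$-vertex graphs of an edge-stable class of bounded $\ca H$-clique-width are induced subgraphs of one graph with $n(\log n)^{O(1)}$ vertices.
Equivalently, they have adjacency labels of $\log_2 n+O(\log\log n)$ bits.
We prove the same bound for every first-order transduction of a proper minor-closed class.
In both theorems the order of the term $\log\log n$ is optimal.

For planar graphs, the best earlier bound known to us is $n\cdot2^{O(\sqrt{\log n})}$ vertices.
For dense classes such as map graphs, we know of no earlier bound of the form $n^{1+o(1)}$.
We also show that excluding a biclique does not turn hereditary product structure into the traditional one, which answers a question of Hlin\v{e}n\'y and Jedelsk\'y.
\end{abstract}
\end{frontmatter}

\section{Introduction}

A graph is \emph{induced-universal} for a set of graphs if it contains each of them as an induced subgraph.
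Kannan, Naor and Rudich~\cite{KNR} observed that such a graph on $2^f$ vertices amounts to a way of giving the vertices $f$-bit \emph{labels} from which adjacency can be decided.
They used $4\log n$ bits for $n$-vertex planar graphs, and the right length in this case has been a central question of the area ever since.
Forests need $\log n+O(1)$ bits~\cite{ADK}, and $\log n+O(\log\log n)$ bits suffice for bounded tree-width~\cite{GL}.

The decisive tool for planar graphs was the product structure theorem of Dujmovi\'c, Joret, Micek, Morin, Ueckerdt and Wood~\cite{DJMMUW}.
It led to labels of $(\frac43+o(1))\log n$ bits~\cite{BGP}, then to the asymptotically optimal $\log n+O(\sqrt{\log n\log\log n})$ bits~\cite{DEGJMM}, and then to $\log n+O(\sqrt{\log n})$ bits~\cite{GJ}.
The bound $(1+o(1))\log n$ has recently been extended to all proper minor-closed classes~\cite{DGJMMW}.
These are the best bounds known to us, and they have two shortcomings.
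The universal graphs exceed the trivial bound $n$ by more than any power of $\log n$.
Moreover, the methods apply only to sparse graphs.
Already for map graphs or squares of planar graphs, we know only of labels of $O(\log n)$ bits with a large constant, obtained for example from twin-width~\cite{TW2}.

Hlin\v{e}n\'y and Jedelsk\'y~\cite{HJ} introduced $\ca H$-clique-width as a form of product structure that is based on induced subgraphs and admits dense graphs.
For $\ca H$ the class of reflexive paths, it is bounded on planar graphs~\cite{HJ} and, up to bounded perturbations, on all their first-order transductions~\cite{HJtrans}.
Since induced-universal graphs are the main application of product structure that concerns induced subgraphs, they are a natural test of the new concept.
We show that it passes this test for edge-stable classes, with a better bound than the one known for planar graphs.

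\subsection*{Overview of results}

Definitions are in Section~\ref{sec:prelim}.
Constants hidden in the $O$-notation depend on the class under consideration.

\begin{theorem}\label{thm:stable}
Let $\ca H$ be a class of loop graphs of polynomial growth.
Every edge-stable class of bounded $\ca H$-clique-width has adjacency labels of $\log n+O(\log\log n)$ bits.
\end{theorem}

Minor-closed classes need not have product structure.
With a further construction we cover them too, together with everything that first-order logic can define in them.

\begin{theorem}\label{thm:trans}
Let $\ca C$ be a proper minor-closed class or a class of bounded layered tree-width.
Every first-order transduction of $\ca C$ has adjacency labels of $\log n+O(\log\log n)$ bits.
\end{theorem}

\begin{corollary}\label{cor:univ}
The $n$-vertex graphs of each of the following classes have an induced-universal graph with $n(\log n)^{O(1)}$ vertices:
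planar graphs, any proper minor-closed class, any class admitting product structure, map graphs, and the $r$-th powers of the graphs of a proper minor-closed class for fixed~$r$.
\end{corollary}

Both theorems apply to disjoint unions of cliques, which need $\log n+\log\log n-O(1)$ bits (Proposition~\ref{pro:lower}).
So both are optimal up to the constant in the second-order term.
We prove no such lower bound for planar graphs themselves.

Lastly, we answer Problem~7.3 of~\cite{HJ} in the negative.
Thus Theorem~\ref{thm:stable} goes beyond traditional product structure even when $\ca H$ consists of paths and the graphs are sparse.

\begin{theorem}\label{thm:noprod}
The graphs of $\ca P^\circ$-clique-width at most $2$ with no $K_{4,4}$ subgraph do not admit product structure.
\end{theorem}

The earlier planar schemes keep a search tree for each row of the product and name a vertex by its path in this tree.
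Bits are then lost both on the levels of the trees and in describing how the trees change.
We keep one tree for all rows and let each row allocate intervals of the real line to its nodes.
A level then wastes only a factor close to $1$, and two neighbouring rows need to differ on only one level.

Several ingredients come from earlier work.
Smoothing the weights across rows and refreshing one part of the tree at a time go back to~\cite{DEGJMM}.
Intervals with rounded lengths were used for ancestry labels in~\cite{FK,DKR}.
The votes in Section~\ref{sec:stable} are the predictions of Littlestone's learning algorithm~\cite{Lit}, and the fact that stability makes bounded clique-width behave like bounded tree-width is due to~\cite{NORS}.
Lemma~\ref{lem:lists} is a standard concentrator argument, similar to one in~\cite{EJM}.
Evaluating formulas through weakly reachable vertices follows~\cite{PST,Dreier,GGJPT}.

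\subsection*{Paper organisation}
Section~\ref{sec:prelim} gives the definitions and the results that we quote.
Section~\ref{sec:addr} constructs the intervals on which both labelling schemes rest.
Theorem~\ref{thm:stable} is proved in Section~\ref{sec:stable} and Theorem~\ref{thm:trans} in Section~\ref{sec:minor}.
Section~\ref{sec:lower} contains the lower bound and Theorem~\ref{thm:noprod}, and Section~\ref{sec:conclu} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, except that a \emph{loop graph} may have loops.
Logarithms are binary.
Every node of a rooted tree counts as its own ancestor.
In a \emph{binary} tree, each inner node has a left and a right child.

A class has \emph{adjacency labels of $f(n)$ bits} if, for each $n$, there is a decoder with the following property.
The vertices of every $n$-vertex graph of the class can be given distinct labels of at most $f(n)$ bits, such that the decoder determines from two labels whether their vertices are adjacent.
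The set of all possible labels then carries an induced-universal graph with $O(2^{f(n)})$ vertices.

\subparagraph{Product structure.}
In the strong product $G_1\boxtimes G_2$, distinct vertices $[u_1,u_2]$ and $[v_1,v_2]$ are adjacent if $u_i$ and $v_i$ are equal or adjacent for both $i=1,2$.
A class \emph{admits product structure} if its graphs are subgraphs of products $P\boxtimes M$, with $P$ a path and $M$ of bounded tree-width.

A \emph{layering} maps the vertices to integers so that the ends of each edge differ by at most one.
A graph has \emph{layered tree-width} at most $k$ if it has a layering and a tree decomposition whose bags contain at most $k$ vertices of each layer.
Product structure implies bounded layered tree-width.

The \emph{torso} at a node of a tree decomposition is the graph induced by its bag, with the intersection with each neighbouring bag made into a clique.
We call a graph \emph{$k$-assembled} if it has a tree decomposition in which each torso has layered tree-width at most $k$ after deleting at most $k$ \emph{apex} vertices.
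The following is a form of the graph minor structure theorem of Robertson and Seymour.

\begin{theorem}[\cite{DMW,DJMMUW}]\label{thm:gms}
For every proper minor-closed class there is $k$ such that all its graphs are $k$-assembled.
\end{theorem}

\subparagraph{$\ca H$-clique-width.}
Let $H$ be a loop graph.
An \emph{$(H,\ell)$-expression}~\cite{HJ} creates vertices, each with a colour from $\{1,\dots,\ell\}$ and a permanent \emph{parameter vertex} from $V(H)$.
It may take disjoint unions and replace one colour by another.
For colours $i\ne j$, it may also join every pair of vertices coloured $i$ and $j$ whose parameter vertices are adjacent in~$H$ (a loop makes a vertex adjacent to itself).
The \emph{$\ca H$-clique-width} of $G$ is the least $\ell$ such that $G$ is built by an $(H,\ell)$-expression with $H\in\ca H$.

Let $\ca P^\circ$ be the class of paths with a loop at every vertex.
For $\ell\ge2$, the graphs of $\ca P^\circ$-clique-width at most $\ell$ are the induced subgraphs of products $P\boxtimes M$ with $M$ of clique-width at most $\ell$ \cite[Theorem~4.1]{HJ}.

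The class $\ca H$ has \emph{polynomial growth} if, for some $\alpha$, all balls of radius $r\ge2$ in its graphs have at most $r^\alpha$ vertices.
Two points of $\ZZ^d$ are \emph{close} if they differ by at most one in every coordinate.

\begin{theorem}[Krauthgamer and Lee~\cite{KL}]\label{thm:KL}
If $\ca H$ has polynomial growth, then there is $d$ such that every $H\in\ca H$ has an injection $V(H)\to\ZZ^d$ that maps adjacent vertices to close points.
\end{theorem}

\subparagraph{Stability.}
A \emph{ladder of order $m$} consists of vertices $a_1,\dots,a_m$ and $b_1,\dots,b_m$ such that $a_ib_j$ is an edge exactly when $i\le j$.
A class is \emph{edge-stable} if its ladders have bounded order.
In particular, every class that excludes some biclique as a subgraph is edge-stable.

The \emph{rank} $\rk(C)$ of a vertex set $C$ is defined recursively.
The empty set has rank $-1$, and every other set has rank at least $0$.
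For $j\ge0$, we have $\rk(C)\ge j+1$ if and only if, for some vertex $v$, both $C\cap N(v)$ and $C\setminus N(v)$ have rank at least $j$.
Rank is monotone under inclusion.

\begin{theorem}[Shelah; see {\cite[Lemma~6.7.9]{Hodges}}]\label{thm:rank}
In an edge-stable class, the ranks of all vertex sets are bounded by a constant.
\end{theorem}

\subparagraph{Transductions.}
A \emph{first-order transduction} is given by a finite set of colours and a symmetric first-order formula $\varphi(x,y)$.
It colours a graph $G$ arbitrarily, selects a set $U\subseteq V(G)$, and outputs the graph on $U$ whose edges are the pairs satisfying $\varphi$.
A \emph{transduction of a class} is any class of outputs of one fixed transduction on its graphs.
Some authors also allow a bounded number of copies of each vertex.
This makes no difference to Theorem~\ref{thm:trans}, because copies can be simulated by pendant vertices.

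\begin{theorem}[\cite{PST,Dreier}, as formulated in \cite{GGJPT}]\label{thm:FV}
For every such $\varphi$ there is $r$ such that, for every $p$, there is a finite set $\Gamma$ with the following property.
For every coloured graph $G$ and every set $Y$ of at most $p$ vertices, there are $\gamma_Y:V(G)\to\Gamma$ and $E_Y\subseteq\Gamma^2$ such that
\[ G\models\varphi(u,v)\iff(\gamma_Y(u),\gamma_Y(v))\in E_Y \]
whenever every $u$--$v$ path of length at most $r$ meets~$Y$.
\end{theorem}

Given a linear order of the vertices, $v$ \emph{weakly $r$-reaches} $w$ if some $v$--$w$ path of length at most $r$ has $w$ as its least vertex.
Both kinds of classes in Theorem~\ref{thm:trans} have bounded expansion (see~\cite{DMW} for layered tree-width), so the next result applies to them.

\begin{theorem}[Zhu~\cite{Zhu}]\label{thm:wcol}
For every class of bounded expansion and every $r$ there is $p$ such that each graph of the class has a vertex order in which every vertex weakly $r$-reaches at most $p$ vertices.
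\end{theorem}

\section{Addresses in a Product}\label{sec:addr}

Fix $n$, and let $h$ be the least power of two with $h\ge200\log^2(2n)$.
Then $\log h=O(\log\log n)$.

A \emph{float} is a number $m2^j$ with integers $m,j$ such that $h\le m<2h$.
Its \emph{unit} is $2^j$.
The unit of a float divides the units of all larger floats.
For $y>0$, let $\fl(y)$ be the least float that is at least $y$, so that
\[ y\le\fl(y)\le e^{1/h}y. \]
An interval $[a,b)$ is \emph{round} if its length is a float and $a$, hence also $b$, is a multiple of the unit of this float.

A \emph{hint} is a string of $O(\log h)$ bits.
All floats that we use lie between $2^{-O(h)}$ and $2^{O(h)}$, so each of them fits into a hint.
An object is \emph{deducible} from another one if a fixed rule, depending only on $n$ and on the constants in force, computes the former from the latter and a hint.
A bounded number of deductions can be combined into one.

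\begin{lemma}\label{lem:round}
\begin{enumerate}[a)]
\item At most $4h^2W/w$ round intervals of length at least $w$ lie in $[0,W)$.
\item A round interval is deducible from any of its nonempty subintervals.
\item If $I$ is round and $c\le|I|$ is a float, then the initial and the final part of $I$ of length $c$ are round and deducible from~$I$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The unit $2^j$ exceeds $w/(2h)$.
For each $j$ there are $h$ lengths and at most $W/2^j$ left ends.
Sum over~$j$.

b) The hint gives the length, hence the unit, and the number of whole units between the two left ends.
This number is less than $2h$.

c) The unit of $c$ divides the unit of $|I|$, and $c$ is the hint.
\end{proof}

The next lemma is the core of the paper.
Its point is part~(c): an interval can be followed from one row to the next at the cost of a hint, however differently the two rows are weighted.

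\begin{lemma}\label{lem:addr}
For every $d\ge0$ there is $\kappa$ such that the following holds.
Let $T$ be a binary tree of height at most $h$, and let $Z=\{1,\dots,2^h\}^d$ be the set of \emph{rows}.
For each row $z$ and leaf $x$, let $\mu(z,x)$ be a weight between $2^{-O(h)}$ and $2^{O(h)}$, and let $W$ be the sum of all weights.
Then there are round intervals $I(z,t)\subseteq[0,h^\kappa W)$, for $z\in Z$ and $t\in V(T)$, such that:
\begin{enumerate}[(a)]
\item $I(z,t)\subseteq I(z,t')$ if $t'$ is an ancestor of $t$, while $I(z,t)$ and $I(z',t')$ are disjoint if $z\ne z'$ or if $t,t'$ are incomparable;
\item $|I(z,x)|\ge\mu(z,x)$ for every leaf $x$;
\item $I(z',x)$ is deducible from $I(z,x)$ if $x$ is a leaf and $\|z-z'\|_1=1$;
\item $I(z,x')$ is deducible from $I(z,x)$ if $x,x'$ are consecutive leaves, in either order.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose the lengths.
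For $z\in\ZZ^d$ and $t\in V(T)$, let
\[ \nu(z,t)=\sum_{y\in Z}\ \sum_{x\text{ leaf below }t}\mu(y,x)\exp\Big(-\frac{\|z-y\|_1}{(d+1)h^2}\Big). \]
The value at an inner node is the sum of the values at its children.
If each coordinate of $z$ changes by at most $h$, then $\nu(z,t)$ changes by a factor of at most $e^{1/h}$.
Since $\sum_{m\in\ZZ}e^{-|m|/a}\le3a$ for $a\ge1$, we also have
\begin{equation}\label{eq:total}
\sum_{z\in Z}\nu(z,\rt)\le\big(3(d+1)h^2\big)^d\,W.
\end{equation}

For $0\le j\le h$, let $z^{(j)}$ arise from $z$ by rounding each coordinate down to an integer congruent to $j$ modulo $h+1$.
For a node $t$ of depth $j$, put
\[ c(z,t)=\fl\big(e^{3(h-j+1)/h}\,\nu(z^{(j)},t)\big). \]
Then
\begin{equation}\label{eq:cap}
e^{(3(h-j)+2)/h}\,\nu(z,t)\ \le\ c(z,t)\ \le\ e^{(3(h-j)+5)/h}\,\nu(z,t).
\end{equation}
The factor in the upper bound for depth $j+1$ equals the factor in the lower bound for depth $j$.
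Hence $c(z,t)$ is at least the sum of the values $c(z,\cdot)$ at the children of $t$.
Moreover, $c(z,x)\ge\mu(z,x)$ for leaves $x$, and $c(z,t)\le e^4\nu(z,t)$ for all~$t$.

Next we place the intervals of the root, by induction on $d$.
For $d=0$, take $I(z,\rt)=[0,c(z,\rt))$.
For $d\ge1$, view the last coordinate of $z$ as a leaf of the complete binary tree of height $h$.
Apply the lemma for $d-1$ to this tree, with the weights $c(z,\rt)$.
This gives disjoint round intervals $I'(z)$ of length at least $c(z,\rt)$, which lie in $[0,h^{O(1)}W)$ by \eqref{eq:total}.
Let $I(z,\rt)$ be the initial part of $I'(z)$ of length $c(z,\rt)$.
By (c) and (d) for $d-1$ and by Lemma~\ref{lem:round},
\begin{equation}\label{eq:root}
I(z',\rt)\text{ is deducible from }I(z,\rt)\text{ whenever }\|z-z'\|_1=1.
\end{equation}

Now go down the tree.
A left child $s$ of $t$ receives the initial part of $I(z,t)$ of length $c(z,s)$.
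A right child $s$ receives the final part of length $c(z,s)$.
These intervals are round, and (a) and (b) hold.

For (c), consider the distance from the left end of $I(z,\rt)$ to the left end of $I(z,x)$.
It equals
\begin{equation}\label{eq:offset}
\sum_s\big(c(z,s^\uparrow)-c(z,s)\big),
\end{equation}
where $s$ runs over the ancestors of $x$ that are right children, and $s^\uparrow$ is the parent of $s$.
If $\|z-z'\|_1=1$, then $z^{(j)}\ne z'^{(j)}$ for exactly one $j$.
So $c(z,t)\ne c(z',t)$ for at most one ancestor $t$ of $x$.
Passing from $z$ to $z'$ therefore changes \eqref{eq:offset} by $0$ or by $\pm(c(z',t)-c(z,t))$, and this amount fits into a hint.

From $I(z,x)$ we deduce $I(z,\rt)$, which gives the value of \eqref{eq:offset} for $z$.
We deduce $I(z',\rt)$ by \eqref{eq:root}.
The change of \eqref{eq:offset} and the float $c(z',x)$ then determine $I(z',x)$.

For (d), let $x'$ follow $x$; the other case is symmetric.
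Let $t$ be their lowest common ancestor and $s$ its right child.
From $I(z,x)$ we deduce $I(z,t)$ and then its final part $I(z,s)$.
Since $x'$ is the leftmost leaf below $s$, the interval $I(z,x')$ is an initial part of $I(z,s)$, and so it is deducible too.
\end{proof}

\section{Stable Classes of Bounded $\ca H$-Clique-Width}\label{sec:stable}

We need only the following consequence of an $(H,\ell)$-expression.

\begin{definition}
A \emph{layout} of $G$ in $\ZZ^d$ consists of a \emph{row} $z_v\in\ZZ^d$ for each vertex $v$, such that adjacent vertices have close rows, and of a binary tree $T$ with leaf set $V(G)$.
Let $V_t$ be the set of leaves below a node $t$.
Partition $V_t$ into classes of vertices with the same row and the same neighbours outside $V_t$.
A \emph{cell at $t$} is a pair $(t,C)$, where $C$ is such a class.
The layout has \emph{width} at most $k$ if every node has at most $k$ cells in each row.
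\end{definition}

\begin{lemma}\label{lem:layout}
Let $G$ be an $n$-vertex graph built by an $(H,\ell)$-expression, and let $H$ have an injection into $\ZZ^d$ as in Theorem~\ref{thm:KL}.
Then $G$ has a layout of width at most $\ell2^{3^d\ell}$, with rows in $\{1,\dots,n\}^d$ and a tree of height at most $6\log n$.
\end{lemma}

\begin{proof}
Let $z_v$ be the image of the parameter vertex of $v$.
In each coordinate, renumber the values that occur by $1,2,\dots$ in increasing order.
This keeps distinct rows distinct and close rows close.
Let $T$ be the tree of the union operations.
Vertices with the same colour and parameter vertex in a subexpression have the same neighbours outside it.
So we have a layout of width at most $\ell$.

We balance the tree in the usual way (cf.~\cite{CV}).
Call a nonempty set \emph{simple} if it has the form $V_t$, or the form $V_t\setminus V_{t'}$ with $t'$ below $t$.
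A vertex of $V_t\setminus V_{t'}$ is complete or anticomplete to each cell at $t'$, and it can have neighbours in only $3^d$ rows.
Hence the vertices of one row in a simple set have at most $\ell2^{3^d\ell}$ different neighbourhoods outside that set.

It remains to split $V(G)$ recursively into simple sets.
Let $X$ be simple of size $m\ge2$.
\begin{itemize}
\item If $X=V_t$, choose $s$ below $t$ with $m/3\le|V_s|\le2m/3$, and split $X$ into $V_s$ and $V_t\setminus V_s$.
\item If $X=V_t\setminus V_{t'}$, let $s$ be the lowest node on the $t$--$t'$ path with $|V_t\setminus V_s|\le m/2$.
Let $s'$ be its child on this path and $s''$ its other child.
Split off $V_{s'}\setminus V_{t'}$, which has fewer than $m/2$ elements.
Split the rest into $V_t\setminus V_s$ and $V_{s''}$, and then split $V_{s''}$ as in the first case.
\end{itemize}
Splits with an empty side and splits of singletons are skipped.
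Within three levels, all sets have size at most $2m/3$.
So the new tree has height at most $3\log_{3/2}n\le6\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $G$ be an $n$-vertex graph of the class.
Take the layout given by Theorem~\ref{thm:KL} and Lemma~\ref{lem:layout}, with tree $T$ and width $k$.
By Theorem~\ref{thm:rank}, all vertex sets have rank at most a constant~$q$.

If $(t,C)$ is a cell and $t$ is not the root, then $C$ lies within one cell at $t^\uparrow$, which we call its \emph{parent cell}.
The rank of a cell is the rank of its vertex set, and it does not decrease on passing to the parent cell.
A cell is a \emph{head} if it is at the root or if its parent cell has larger rank.
The \emph{head of} a cell is the first head met on the way up from it, starting with the cell itself.
A cell and its head have the same rank, and every vertex belongs to at most $q+1$ heads.

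The \emph{vote} of a head $(t,C)$ on a vertex $v$ is `yes' if $\rk(C\cap N(v))=\rk(C)$, and `no' otherwise.

\begin{claim}\label{clm:vote}
Let $(s,D)$ be a cell, $u\in D$ and $v\notin V_s$.
Then $uv\in E(G)$ if and only if the head of $(s,D)$ votes `yes' on~$v$.
\end{claim}

\begin{proof}[Subproof]
Let $(t,C)$ be the head, so $D\subseteq C$ and $\rk(D)=\rk(C)$.
If $uv\in E(G)$, then $D\subseteq C\cap N(v)$, and the vote is `yes'.
Otherwise $D\subseteq C\setminus N(v)$, so $\rk(C\setminus N(v))=\rk(C)$.
By the definition of rank, $C\cap N(v)$ must then have smaller rank.
\end{proof}

The \emph{code} of a head consists of the depth of its node, a bit telling whether this node is a left child, its row modulo $3$ in each coordinate, and its number among the at most $k$ cells of that node and row.
A code has $O(\log h)$ bits.
A head is \emph{visible} from a vertex $v$ if its row is close to $z_v$ and its node is the root or a child of an ancestor of $v$.
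Distinct heads visible from $v$ have distinct codes.

Apply Lemma~\ref{lem:addr} to $T$, with $\mu(z_v,v)=1$ for every vertex $v$ and all other weights equal to $2^{-(d+1)h}$.
The total weight is at most $n+1$.
The label of $v$ consists of:
\begin{enumerate}[(L1)]
\item the interval $I(z_v,v)$;
\item hints that give $I(z_v,\rt)$, and $I(z,v)$ for every row $z\in Z$ close to $z_v$;
\item for each head $(t,C)$ containing $v$, its code and, unless $t$ is the root, a hint that gives $I(z_v,t^\uparrow)$;
\item a \emph{table}: for each head $(t,C)$ containing $v$, and each cell in a row close to $z_v$ at $t$ or at the sibling of $t$, the code of the head of that cell and the vote of that head on~$v$.
\end{enumerate}
The intervals in (L1) are pairwise disjoint, so the labels are distinct.
They have length at least $1$, so by Lemma~\ref{lem:round}\,a) they take $\log n+O(\log h)$ bits.
The other items consist of a bounded number of hints, codes and votes.
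Note that every head in the table of $v$ is visible from~$v$.

We now decode the labels of distinct vertices $u$ and $v$.
The rows $z_u$ and $z_v$ are close exactly when one of the intervals $I(z,v)$ from (L2) lies in $I(z_u,\rt)$.
If they are not close, then $u$ and $v$ are not adjacent.
Otherwise we have found $I(z_u,v)$.
By Lemma~\ref{lem:addr}(a), a node $t$ is an ancestor of $v$ exactly when $I(z_u,v)\subseteq I(z_u,t)$.
So (L3) tells us which heads containing $u$ are visible from $v$.
Let $A$ be the lowest of them, and define $B$ in the same way with the roles of $u$ and $v$ exchanged.

Let $t_u$ and $t_v$ be the children of the lowest common ancestor of $u$ and $v$ that lie above $u$ and $v$, respectively.
A head containing $u$ is visible from $v$ exactly when its node is an ancestor of $t_u$.
Thus $A$ is the head of the cell of $u$ at $t_u$, and $B$ is the head of the cell of $v$ at $t_v$.

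If the code of $A$ occurs in the table of $v$, then it denotes $A$ there, because $A$ is visible from $v$.
By Claim~\ref{clm:vote}, the stored vote tells whether $uv$ is an edge.
The same holds if the code of $B$ occurs in the table of~$u$.

It remains to see that one of these cases occurs.
Let $a$ and $b$ be the nodes of $A$ and $B$, and assume by symmetry that $b$ is at least as deep as $a$.
If $b=t_v$, then the table of $v$ covers the cell of $u$ at the sibling $t_u$, and the head of this cell is $A$.
Otherwise $b$ lies on the path from $t_u$ up to $a$.
Then the table of $v$ covers the cell of $u$ at $b$, and its head is again~$A$.
\end{proof}

\section{Minor-Closed Classes and Their Transductions}\label{sec:minor}

In a $k$-assembled graph, Lemma~\ref{lem:addr} has to be applied to each torso.
Every application enlarges the address space by a factor of $h^{O(1)}$, and we cannot afford this on each of $\log n$ nested levels.
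So we pack the addresses almost without gaps, in such a way that they can be recovered from hints.

\begin{lemma}\label{lem:lists}
Let $\ca A$ be a set of size $M\ge1$, and let $g\ge0$ be an integer.
There are lists $L_1,\dots,L_{M+g}$, each of
\[ \beta=\Big\lceil\frac{M\ln(4M(M+g))}{g+1}\Big\rceil \]
elements of $\ca A$, such that every $Y\subseteq\ca A$ has an injection $\iota:Y\to\{1,\dots,|Y|+g\}$ with $y\in L_{\iota(y)}$ for all $y\in Y$.
\end{lemma}

\begin{proof}
By Hall's theorem, it suffices that every set of $j\ge1$ elements misses at most $g$ of the lists $L_1,\dots,L_{j+g}$.
Choose all entries independently and uniformly at random.
There are at most $M^j$ sets of size $j$, and $\binom{j+g}{g+1}=\binom{j+g}{j-1}\le(M+g)^j$ choices of $g+1$ lists.
A given set misses $g+1$ given lists with probability at most $e^{-j\beta(g+1)/M}$.
So the probability of failure is at most $\sum_{j\ge1}4^{-j}<1$.
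\end{proof}

We also need the following form of the centroid decomposition.

\begin{lemma}\label{lem:centroid}
Let $S$ be a tree, $Y$ a nonempty set of size at most $n$, and $\phi:Y\to V(S)$ a map.
There is a rooted tree $R$ with leaf set $Y$ and height at most $\log(2n)$, in which each inner node $\rho$ has a \emph{centre} $s_\rho\in V(S)$, such that:
\begin{enumerate}[(i)]
\item if $\sigma$ is a child of $\rho$, then either $\sigma$ is a leaf with $\phi(\sigma)=s_\rho$, or $\phi$ maps all leaves below $\sigma$ into one component of $S-s_\rho$;
\item for every subtree $S'$ of $S$ that meets $\phi(Y)$, some inner node $\rho$ has $s_\rho\in V(S')$ and is an ancestor of every $y$ with $\phi(y)\in V(S')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the centre $s$ of the root so that each component of $S-s$ receives at most half of $Y$.
Make the elements mapped to $s$ children of the root, and recurse on the components that receive some element.
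This gives (i) and the bound on the height.
For (ii), start at the root.
While $S'$ avoids the current centre, it lies in one component.
This component receives an element of $Y$, and we descend into it.
\end{proof}

\begin{theorem}\label{thm:names}
Fix $k$, $r$ and $p$.
Let $G$ be a $k$-assembled graph with an indexed family of \emph{clusters}.
These are vertex sets that induce connected subgraphs of radius at most $r$, such that each vertex lies in at most $p$ of them.
Let $U$ be a set of $n$ vertices of $G$.

Then the clusters meeting $U$ can be given distinct names, and the vertices of $U$ can be given distinct labels of $\log n+O(\log\log n)$ bits, with the following property.
A rule depending only on $n,k,r,p$ computes from the label of $u$ a list of the names of all clusters containing~$u$.
\end{theorem}

Note that the bound does not depend on the size of~$G$.

\begin{proof}
Let $(B_s:s\in V(S))$ be a tree decomposition showing that $G$ is $k$-assembled.
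For $u\in U$, let $\phi(u)$ be a node whose bag contains $u$, and let $R$ be the tree given by Lemma~\ref{lem:centroid}.
For a node $\sigma$ of $R$, let $w(\sigma)$ be the number of leaves below it and $\eta(\sigma)$ the height of its subtree.
Put
\[ \lambda(\sigma)=\fl\big(e^{3\eta(\sigma)/h}\,w(\sigma)\big). \]
By the choice of $h$, we have $w(\sigma)\le\lambda(\sigma)\le2w(\sigma)$.
Leaves have $\lambda=1$.

\medskip\noindent\emph{Addresses within a torso.}
Let $\rho$ be an inner node of $R$ with centre $s$.
Let $G_\rho$ be the torso at $s$ without its apex vertices.
Fix a layering of $G_\rho$ and a tree decomposition, with tree $S_\rho$, that witness layered tree-width at most $k$.

For a child $\sigma$ of $\rho$ we define a clique $K_\sigma$ of the torso.
If $\sigma$ is a leaf, then $K_\sigma=\{\sigma\}$.
Otherwise $K_\sigma=B_s\cap B_{s'}$, where $s'$ is the neighbour of $s$ in the component given by Lemma~\ref{lem:centroid}(i).
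Let $\phi_\rho(\sigma)$ be a node of $S_\rho$ whose bag contains $K_\sigma\cap V(G_\rho)$, and let $i_\sigma$ be the layer of some vertex of this set.
If the set is empty, choose both arbitrarily.
Renumber the values $i_\sigma$ by $1,2,\dots$ in increasing order, and let $z_\sigma$ be the number given to $i_\sigma$.
Then $|z_\sigma-z_{\sigma'}|\le|i_\sigma-i_{\sigma'}|$.

Apply Lemma~\ref{lem:centroid} to $\phi_\rho$.
This gives a tree $R_\rho$ whose leaves are the children of $\rho$.
Replace each node and its children by a balanced binary tree, suppressing nodes with one child.
The resulting binary tree $T_\rho$ has height at most $\log^2(2n)\le h$.
We identify each node of $R_\rho$ with the node of $T_\rho$ that has the same leaves below it.

Now apply Lemma~\ref{lem:addr} with $d=1$ to $T_\rho$, taking $\mu(z_\sigma,\sigma)=\lambda(\sigma)$ and all other weights equal to $2^{-2h}$.
The total weight is at most $3\lambda(\rho)$.
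Denote the resulting intervals by $I_\rho(z,t)$, and call $I_\rho(z_\sigma,\sigma)$ the \emph{address} of~$\sigma$.

\begin{claim}\label{clm:pack}
There are round intervals $J_\sigma$ of length $\lambda(\sigma)$, for $\sigma\in V(R)$, with the following properties.
The interval of the root starts at $0$.
The intervals of the children of any node $\rho$ are disjoint subintervals of $J_\rho$.
The address of each child $\sigma$ is deducible from $J_\sigma$.
\end{claim}

\begin{proof}[Subproof]
Suppose that $J_\rho$ has been placed.
Group the children of $\rho$ by their value of $\lambda$.
There are at most $h^2$ groups, because all these values are floats between $1$ and $2n$.

Consider a group of $m$ children with value $\lambda$.
Their addresses are distinct members of the set $\ca A$ of all round intervals in $[0,3h^\kappa\lambda(\rho))$ of length at least $\lambda$.
By Lemma~\ref{lem:round}\,a), we have $|\ca A|\le12h^{\kappa+2}\lambda(\rho)/\lambda$.
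Apply Lemma~\ref{lem:lists} with $g=\lfloor h^{-4}\lambda(\rho)/\lambda\rfloor$.
Since $|\ca A|/(g+1)\le12h^{\kappa+6}$, the lists have length $h^{O(1)}$.
They are fixed in advance for each pair $(\lambda(\rho),\lambda)$ and do not depend on~$G$.

Reserve a \emph{block} of length $\fl((m+g)\lambda)$ for the group.
For all children $\sigma$ we have $\lambda(\sigma)\le e^{(3\eta(\rho)-2)/h}w(\sigma)$.
So the blocks have total length at most
\[ e^{1/h}\Big(\sum_\sigma\lambda(\sigma)+h^{-2}\lambda(\rho)\Big)
\le e^{1/h}\Big(e^{(3\eta(\rho)-2)/h}+\frac1h\Big)w(\rho)
\le e^{3\eta(\rho)/h}w(\rho)\le\lambda(\rho). \]
Place the blocks side by side from the left end of $J_\rho$, in non-increasing order of length.
Then all of them are round.
Cut $m+g$ consecutive \emph{slots} of length $\lambda$ from the left end of each block; these are round as well.
By Lemma~\ref{lem:lists}, the children of the group can be given distinct slots such that a child in slot $j$ has its address in $L_j$.
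Let $J_\sigma$ be the slot of~$\sigma$.

From $J_\sigma$ we deduce its block and $J_\rho$ by Lemma~\ref{lem:round}\,b).
These determine $j$ and the list $L_j$.
One more hint selects the address from this list.
\end{proof}

\noindent\emph{Names.}
Let $X$ be a cluster meeting $U$.
The nodes of $S$ whose bags meet $X$ form a subtree.
By Lemma~\ref{lem:centroid}(ii), there is a node $\rho=\rho(X)$ of $R$ that is an ancestor of all of $X\cap U$, and whose centre $s$ satisfies $X\cap B_s\ne\emptyset$.
Call a child of $\rho$ \emph{relevant} if some vertex of $X\cap U$ lies below it.

If $\sigma$ is relevant, then $K_\sigma$ meets $X$.
This is clear if $\sigma$ is a leaf.
Otherwise it holds because the connected set $X$ meets bags on both sides of the edge $ss'$ of $S$.
Furthermore, $X\cap B_s$ induces a connected subgraph of the torso of diameter at most $2r$.
Indeed, each part of a path in $G[X]$ that leaves $B_s$ and returns can be replaced by an edge of the torso.

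If $X$ contains an apex vertex of this torso, let its \emph{key} be $J_\rho$.
For each $\rho$ there are at most $kp$ such clusters.

Otherwise $X\cap B_s\subseteq V(G_\rho)$.
The nodes of $S_\rho$ whose bags meet $X$ form a subtree, which contains $\phi_\rho(\sigma)$ for every relevant $\sigma$.
By Lemma~\ref{lem:centroid}(ii), some inner node $t$ of $R_\rho$ is an ancestor of all relevant $\sigma$, and the bag of its centre meets $X$.
Pick a relevant child $\sigma_0$, and let the \emph{key} of $X$ be the pair
\[ \big(J_\rho,\ I_\rho(z_{\sigma_0},t)\big). \]
For every relevant $\sigma$, all of $X\cap B_s$ lies within $2r+1$ layers of $i_\sigma$.
Hence $|z_\sigma-z_{\sigma_0}|\le4r+2$.
It also follows that at most $(4r+3)kp$ clusters give the same triple $(\rho,t,z_{\sigma_0})$, because each of them meets the bag of the centre of $t$ within $2r+1$ layers of $i_{\sigma_0}$.

Nodes of $R$ with the same interval $J_\rho$ lie on one path from the root.
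Likewise, an interval $I_\rho(z,t)$ determines $z$, and it determines $t$ up to one such path in $R_\rho$.
So only $O(h^2)$ clusters share a key.
The \emph{name} of a cluster is its key together with its number among these clusters.

\medskip\noindent\emph{Labels.}
For $u\in X\cap U$, we show that the name of $X$ is deducible from $J_u$.
Let $\sigma$ be the child of $\rho=\rho(X)$ above $u$.
Both $J_\sigma$ and $J_\rho$ contain $J_u$, so they are deducible from it.
If the key has a second entry, we deduce the address $I_\rho(z_\sigma,\sigma)$ by Claim~\ref{clm:pack}.
We then deduce $I_\rho(z_{\sigma_0},\sigma)$ by at most $4r+2$ uses of Lemma~\ref{lem:addr}(c), and finally its superset $I_\rho(z_{\sigma_0},t)$.
The number of the cluster is one more hint.

The label of $u$ consists of $J_u$ and of these hints for the at most $p$ clusters containing $u$.
The intervals $J_u$ are disjoint round intervals of length $1$ in $[0,2n)$.
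So the labels are distinct and have $\log n+O(\log h)$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
The graphs of $\ca C$ are $k$-assembled for some $k$, by Theorem~\ref{thm:gms} or by taking a single bag.
Let $\varphi$ be the formula of the transduction.
Take $r$ from Theorem~\ref{thm:FV}, then $p$ from Theorem~\ref{thm:wcol}, and then $\Gamma$ from Theorem~\ref{thm:FV}.
Consider an output graph with vertex set $U$, $|U|=n$, obtained from a colouring of $G\in\ca C$.

Order $V(G)$ as in Theorem~\ref{thm:wcol}, and let $Q(v)$ be the set of vertices that $v$ weakly $r$-reaches.
For each vertex $w$, define the cluster $X_w=\{v:w\in Q(v)\}$.
A path witnessing $w\in Q(v)$ lies in $X_w$.
So $X_w$ is connected and has radius at most $r$, and every vertex lies in at most $p$ clusters.

Give each $u\in U$ its label from Theorem~\ref{thm:names}.
This label yields a list of names, one for each element of $Q(u)$.
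For every $Y\subseteq Q(u)$, viewed as a set of positions in this list, append $\gamma_Y(u)$ and $E_Y$ from Theorem~\ref{thm:FV}.
This adds $O(1)$ bits.

Given the labels of $u$ and $v$, the decoder compares names and so finds the positions of $Y=Q(u)\cap Q(v)$ in both lists.
The least vertex of any $u$--$v$ path of length at most $r$ belongs to $Y$.
Hence $\varphi(u,v)$ holds if and only if $(\gamma_Y(u),\gamma_Y(v))\in E_Y$, which can be read from the labels.
\end{proof}

Corollary~\ref{cor:univ} follows.
Indeed, every class is a transduction of itself, adjacency in an $r$-th power is expressed by a first-order formula, and map graphs are induced subgraphs of squares of planar graphs.

\section{Lower Bounds}\label{sec:lower}

Disjoint unions of cliques have clique-width at most $2$ and form an edge-stable class.
They are also the squares of star forests.
So they fall under both Theorem~\ref{thm:stable} (with $\ca H=\ca P^\circ$) and Theorem~\ref{thm:trans}.
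The following bound for them is essentially that of~\cite{ABR}; we include the short proof.

\begin{proposition}\label{pro:lower}
An induced-universal graph for the $n$-vertex disjoint unions of cliques has $\Omega(n\log n)$ vertices.
\end{proposition}

\begin{proof}
We may assume that $n=4^m$.
For $0\le j\le m$, let $V_j$ induce a disjoint union of $n/4^j$ cliques of size $4^j$ in the universal graph.
If $i<j$, each clique of $V_j$ meets at most one clique of $V_i$, so $|V_i\cap V_j|\le4^{i-j}n$.
Hence at least $2n/3$ vertices of $V_j$ lie outside $V_0\cup\dots\cup V_{j-1}$, and there are at least $\frac23(m+1)n$ vertices in all.
\end{proof}

We turn to Problem~7.3 of~\cite{HJ}.
It asks whether the graphs of $\ca P^\circ$-clique-width at most $t$ with no $K_{t,t}$ subgraph admit product structure, for each fixed $t$.
Our example is in the spirit of the graphs with which Bose et al.~\cite{BDJMW} separated layered tree-width from product structure.

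\begin{proof}[Proof of Theorem~\ref{thm:noprod}]
Let $m\ge1$, and let $T$ be the rooted tree in which all leaves have depth $m$ and every inner node has $N=24m^3+1$ children.
Let $M$ be the graph on $V(T)$ that joins each node to its proper ancestors.
It is built by disjoint unions and by adding universal vertices, so it has clique-width at most $2$.
Let $P$ be the path on $1,\dots,3m$.
Let $G$ be the subgraph of $P\boxtimes M$ induced by
\begin{itemize}
\item the vertices $[j,x]$ with $x$ a leaf of $T$ and $1\le j\le3m$, which form a path $P_x$ for each $x$, and
\item the \emph{hubs} $[3i+2,a]$, where $a$ is an inner node of $T$ and $i$ is its depth.
\end{itemize}
Then $G$ has $\ca P^\circ$-clique-width at most $2$.
The hubs are pairwise non-adjacent.
Every other vertex is adjacent to exactly one hub and has degree at most $3$.
So $G$ has no $K_{4,4}$ subgraph.

Suppose that $G\subseteq P'\boxtimes M'$ for a path $P'$, and let $\pi:V(G)\to V(M')$ be the projection.
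Every vertex of $G$ is at distance less than $3m$ from the hub of the root.
So $G$ uses at most $6m$ vertices of $P'$, and every vertex of $M'$ has at most $6m$ preimages under $\pi$.

Since $N>6m^2$, we can greedily choose a path $a_0,\dots,a_{m-1}$ down from the root of $T$ whose hubs have distinct images.
Next we greedily choose $m$ children $x$ of $a_{m-1}$ such that the sets $\pi(V(P_x))$ are pairwise disjoint and avoid the images of these hubs.
This is possible because at most $4m^2$ images are in use at any time, and they exclude at most $24m^3<N$ of the paths $P_x$.

Each chosen set is connected in $M'$ and has a neighbour of the image of each chosen hub.
Thus $M'$ has a $K_{m,m}$ minor, and its tree-width is at least~$m$.
\end{proof}

The answer becomes positive if product structure is relaxed to layered tree-width.
The proof is a layered version of the argument of Gurski and Wanke~\cite{GW}.

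\begin{proposition}
Every class of bounded $\ca P^\circ$-clique-width that excludes $K_{b,b}$ as a subgraph has bounded layered tree-width.
\end{proposition}

\begin{proof}
We may assume that $b\ge2$.
Take a layout in $\ZZ$ of width $k$ from Lemma~\ref{lem:layout}, and use its rows as layers.
Call a cell \emph{large} if it has at least $b$ vertices, and \emph{small} otherwise.
A large cell at $t$ has fewer than $b$ neighbours outside $V_t$.
Let $A_t$ consist of these neighbours, for all large cells at $t$, and of the vertices of the small cells at $t$.
Then $A_t$ has at most $4kb$ vertices in each row.
Let the bag of $t$ be the union of $A_t$ and the corresponding sets of its children.

Fix a vertex $v$.
The ancestors $t$ of $v$ with $v\in A_t$ form a path starting at the leaf $v$.
Suppose that $v\in A_t$ for a node $t$ that is not an ancestor of $v$.
Let $t_1$ and $t_2$ be the children of their lowest common ancestor that lie above $t$ and $v$, respectively.
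At each node from $t$ up to $t_1$, the vertex $v$ is adjacent to a large cell.
The cell of $v$ at $t_2$ is complete to the last of these cells, so it is small.
Hence the bags containing $v$ form a subtree.

For an edge $uv$, define $t_u$ and $t_v$ as in Section~\ref{sec:stable}.
The cells of $u$ at $t_u$ and of $v$ at $t_v$ are complete to each other, so one of them, say the latter, is small.
Let $t$ be the highest node from $u$ up to $t_u$ at which the cell of $u$ is small.
Then the bag of $t^\uparrow$ contains both $u$ and $v$.
\end{proof}

\section{Concluding Remarks}\label{sec:conclu}

Proposition~\ref{pro:lower} uses dense graphs.
For planar graphs, a polylogarithmic factor still separates Corollary~\ref{cor:univ} from the linear lower bound.
Our schemes spend a hint at every vertex, so removing this factor will need a further idea.

\begin{problem}
Do the $n$-vertex planar graphs have an induced-universal graph with $O(n)$ vertices?
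\end{problem}

Polynomial growth in Theorem~\ref{thm:stable} cannot be weakened to bounded degree.
Cubic graphs have bounded $\ca H$-clique-width when $\ca H$ consists of all cubic graphs, and a counting argument shows that they need $(\frac32-o(1))\log n$ bits.
For trees, it is the estimate \eqref{eq:total} that breaks down.

\begin{problem}
Does Theorem~\ref{thm:stable} hold when $\ca H$ consists of the trees of maximum degree $3$, with a loop at every vertex?
\end{problem}

Finally, the decoder of Theorem~\ref{thm:stable} needs only arithmetic on the labels and a look-up in their tables.
The decoder of Theorem~\ref{thm:trans} also uses the lists of Lemma~\ref{lem:lists}, whose existence we proved probabilistically.
We make no claim about its running time.

\begin{thebibliography}{99}

\bibitem{ABR} S.~Alstrup, P.~Bille, T.~Rauhe.
Labeling schemes for small distances in trees.
\emph{SIAM J. Discrete Math.} 19(2), 2005.

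\bibitem{ADK} S.~Alstrup, S.~Dahlgaard, M.~B.~T. Knudsen.
Optimal induced universal graphs and adjacency labeling for trees.
\emph{J. ACM} 64(4), 2017.

\bibitem{BGP} M.~Bonamy, C.~Gavoille, M.~Pilipczuk.
Shorter labeling schemes for planar graphs.
\emph{SIAM J. Discrete Math.} 36(3), 2022.

\bibitem{TW2} \'E.~Bonnet, C.~Geniet, E.~J. Kim, S.~Thomass\'e, R.~Watrigant.
Twin-width II: small classes.
In \emph{SODA}, 2021.

\bibitem{BDJMW} P.~Bose, V.~Dujmovi\'c, M.~Javarsineh, P.~Morin, D.~R. Wood.
Separating layered treewidth and row treewidth.
\emph{Discrete Math. Theor. Comput. Sci.} 24(1), 2022.

\bibitem{CV} B.~Courcelle, R.~Vanicat.
Query efficient implementation of graphs of bounded clique-width.
\emph{Discrete Appl. Math.} 131(1), 2003.

\bibitem{DKR} S.~Dahlgaard, M.~B.~T. Knudsen, N.~Rotbart.
A simple and optimal ancestry labeling scheme for trees.
In \emph{ICALP}, 2015.

\bibitem{Dreier} J.~Dreier.
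Lacon-, shrub- and parity-decompositions: characterizing transductions of bounded expansion classes.
\emph{Log. Methods Comput. Sci.} 19(2), 2023.

\bibitem{DEGJMM} V.~Dujmovi\'c, L.~Esperet, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin.
Adjacency labelling for planar graphs (and beyond).
\emph{J. ACM} 68(6), 2021.

\bibitem{DGJMMW} V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin, D.~R. Wood.
Adjacency labelling for proper minor-closed graph classes.
Preprint, 2026.

\bibitem{DJMMUW} V.~Dujmovi\'c, G.~Joret, P.~Micek, P.~Morin, T.~Ueckerdt, D.~R. Wood.
Planar graphs have bounded queue-number.
\emph{J. ACM} 67(4), 2020.

\bibitem{DMW} V.~Dujmovi\'c, P.~Morin, D.~R. Wood.
Layered separators in minor-closed graph classes with applications.
\emph{J. Combin. Theory Ser. B} 127, 2017.

\bibitem{EJM} L.~Esperet, G.~Joret, P.~Morin.
Sparse universal graphs for planarity.
\emph{J. London Math. Soc.} 108(4), 2023.

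\bibitem{FK} P.~Fraigniaud, A.~Korman.
An optimal ancestry labeling scheme with applications to XML trees and universal posets.
\emph{J. ACM} 63(1), 2016.

\bibitem{GGJPT} J.~Gajarsk\'y, J.~G{\l}adkowski, J.~Jedelsk\'y, M.~Pilipczuk, S.~Toru\'nczyk.
First-order transducibility among classes of sparse graphs.
arXiv:2505.15655, 2025.

\bibitem{GL} C.~Gavoille, A.~Labourel.
Shorter implicit representation for planar graphs and bounded treewidth graphs.
In \emph{ESA}, 2007.

\bibitem{GJ} P.~Gawrychowski, W.~Janczewski.
Simpler adjacency labeling for planar graphs with B-trees.
In \emph{SOSA}, 2022.

\bibitem{GW} F.~Gurski, E.~Wanke.
The tree-width of clique-width bounded graphs without $K_{n,n}$.
In \emph{WG}, 2000.

\bibitem{HJ} P.~Hlin\v{e}n\'y, J.~Jedelsk\'y.
Hereditary graph product structure and $\ca H$-clique-width.
arXiv preprint, first posted 2024; short version in \emph{MFCS}, 2024.

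\bibitem{HJtrans} P.~Hlin\v{e}n\'y, J.~Jedelsk\'y.
Transductions of graph classes admitting product structure.
In \emph{LICS}, 2025.

\bibitem{Hodges} W.~Hodges.
\emph{Model Theory}.
Cambridge University Press, 1993.

\bibitem{KNR} S.~Kannan, M.~Naor, S.~Rudich.
Implicit representation of graphs.
\emph{SIAM J. Discrete Math.} 5(4), 1992.

\bibitem{KL} R.~Krauthgamer, J.~R. Lee.
The intrinsic dimensionality of graphs.
\emph{Combinatorica} 27(5), 2007.

\bibitem{Lit} N.~Littlestone.
Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm.
\emph{Machine Learning} 2(4), 1988.

\bibitem{NORS} J.~Ne\v{s}et\v{r}il, P.~Ossona de Mendez, M.~Pilipczuk, R.~Rabinovich, S.~Siebertz.
Rankwidth meets stability.
In \emph{SODA}, 2021.

\bibitem{PST} M.~Pilipczuk, S.~Siebertz, S.~Toru\'nczyk.
On the number of types in sparse graphs.
In \emph{LICS}, 2018.

\bibitem{Zhu} X.~Zhu.
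Colouring graphs with bounded generalized colouring number.
\emph{Discrete Math.} 309(18), 2009.

\end{thebibliography}
\end{document}
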